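\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\HS}{{\mathrm{HS}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title[The Minami estimate throughout the spectrum]{The Minami estimate throughout the spectrum for the continuum Anderson model in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Minami's estimate, quadratic in the volume and in the length of the energy interval, for the two-dimensional continuum Anderson model. It holds at all energies and all strengths of disorder, and no localization is assumed. The single-site potential may be the characteristic function of the unit square, and the couplings need only have bounded, compactly supported densities. We reduce the estimate to the improbability of one kind of local symmetry, and we show that scattering at the corners of the single-site potential destroys this symmetry.
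\end{abstract}

\maketitle

\section{Introduction}

\subsection{Model}

For the discrete Anderson model on a box $\Lambda$, Minami \cite{Minami} found that the number $N_I$ of eigenvalues in an interval $I$ satisfies
\begin{equation}\label{minami}
\E\big(N_I(N_I-1)\big)\le C\,|I|^2|\Lambda|^2 .
\end{equation}
This is a quantitative form of the principle that randomness removes degeneracies. The known proofs use that each random variable enters through a perturbation of rank one. Naboko, Nichols and Stolz \cite{NNS} studied simplicity of eigenvalues for perturbations of higher rank. As an ultimate goal they named a Minami estimate valid throughout the spectrum of the continuum Anderson model. We prove such an estimate in dimension two.

For $n\in\Z^2$ let $\chi_n$ be the characteristic function of the \emph{cell} $C_n=n+[0,1)^2$. We consider
\begin{equation}\label{model}
H_\omega=-\Delta+V_0+\sum_n\omega_nf_n,\qquad f_n=f(\cdot-n),
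\end{equation}
under the following assumptions.
\begin{itemize}
\item[(A1)] $V_0$ is real, measurable and bounded.
\item[(A2)] $f$ is measurable and $f_-\chi_0\le f\le\chi_0$ for some $f_->0$. The restriction of $f$ to $C_0$ has limits at the two corners $0$ and $e=(1,1)$.
\item[(A3)] The $\omega_n$ are independent and take values in $[-M,M]$. They have densities with a common upper bound.
\end{itemize}
The basic example is $f=\chi_0$, for which the single-site term is as degenerate as it can be.

Let $\Lambda$ be a square of $L\times L$ cells, regarded as a torus. Unless we say otherwise, $H_\omega$ is the operator on $\Lambda$ with periodic boundary conditions, and $N_I=\tr\one_I(H_\omega)$.

\subsection{Results}

\begin{theorem}\label{thm:main}
Assume (A1)--(A3). For every $E_0\in\R$ there are $C$ and $L_0$ such that \eqref{minami} holds for all $L\ge L_0$ and all intervals $I\subset(-\infty,E_0]$.
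\end{theorem}

No relation between $|I|$ and $L$ is required. Some lower bound on $L$ is necessary, as the example $L=1$, $f=\chi_0$, $V_0=0$ shows. The usual consequences of \eqref{minami} now hold without an energy threshold.

\begin{theorem}\label{thm:cons}
Assume (A1)--(A3).

(i) For $L\ge L_0$, the probability that two eigenvalues of $H_\omega$ below $E_0$, counted with multiplicity, have distance at most $\delta$ is bounded by $C|\Lambda|^2\delta$.

(ii) Let $V_0$ be $\Z^2$-periodic and the $\omega_n$ identically distributed. Let $\mathcal I$ be a bounded open interval in the region of complete localization of the operator on $\R^2$. Then almost surely all its eigenvalues in $\mathcal I$ are simple. If the integrated density of states has a positive derivative $n(E)$ at $E\in\mathcal I$, then the eigenvalues of $|\Lambda|(H_\omega-E)$ converge in distribution, as $L\to\infty$, to the Poisson process of intensity $n(E)$.
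\end{theorem}

Part (i) follows by covering the spectrum below $E_0$ with $O(1/\delta)$ overlapping intervals of length $2\delta$. For (ii) we apply the theorem of Combes, Germinet and Klein \cite[Section~2]{CGK2} that both conclusions hold on every interval of complete localization on which \eqref{minami} is valid.

The obstacle to Theorem~\ref{thm:main} is the following. Let $\psi_1,\psi_2$ be real orthonormal eigenfunctions for a double eigenvalue, and put $\Psi=\psi_1+i\psi_2$. The couplings all fail to split the eigenvalue to first order exactly if
\begin{equation}\label{balanced}
\int f_m\Psi^2\,dx=0\qquad\text{for all }m .
\end{equation}
We call such solutions \emph{balanced}. They do occur at high energy: take $f=\chi_0$, zero potential and $\Psi=e^{2\pi ix_1}$.

In Section~\ref{sec:criterion} we prove a general criterion, Theorem~\ref{thm:criterion}, by which \eqref{minami} holds if approximately balanced solutions are improbable. To verify it we differentiate \eqref{balanced} in the couplings. Sections~\ref{sec:DF} and~\ref{sec:rank} show that the rank of the resulting matrix is proportional to the volume. This statement, Theorem~\ref{thm:rank}, is deterministic and holds for every bounded potential. In Section~\ref{sec:local} we deduce the hypothesis of the criterion, which completes the proof of Theorem~\ref{thm:main}.

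Two restrictions remain. The argument of Section~\ref{sec:DF} is two-dimensional, and Section~\ref{sec:rank} needs the jump of $f$ at the corners. We make no claim for dimension three or for smooth $f$.

\subsection{Context}

Other proofs and extensions of \eqref{minami} for the discrete model are found in \cite{GV,BHS,CGK1}. Its consequences in the localized regime include simplicity \cite{KM}, first shown in a different way by Simon \cite{Simon}, and a detailed description of spectral statistics \cite{GK}.

For operators on the line, Minami-type bounds in the localized regime are due to Klopp \cite{Klopp}. In higher dimension \eqref{minami} was stated near the bottom of the spectrum in \cite{CGK2}. That proof turned out to have a gap, which does not affect the implication quoted above. Hislop and Krishna \cite{HK} showed that limits of the local statistics in the localized regime are compound Poisson.

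The closest earlier work is by Dietlein and Elgart \cite{DE}. In every dimension $d$, for Lipschitz densities bounded below, and at energies below an explicit threshold, they prove
\[
\mathbb P(N_I\ge2)\le C_KL^{4d}\,|I|\,\big|\log|I|\big|^{-K}\qquad\text{for every }K.
\]
They derive simplicity and Poisson statistics at low energy. They also identify local symmetries of the type \eqref{balanced} as the obstruction, and exclude them by Neumann bracketing. This step is the source of their threshold.

In the plane one expects localization at all energies, so that a bound without threshold is of particular interest there. Pure point spectrum has recently been announced for the planar lattice model with uniform distribution \cite{OpenAI}. We do not use that work.

Several of our tools are borrowed. Lemma~\ref{lem:average} combines spectral averaging \cite{CH} with the monotonicity argument of \cite{CGK1}. Section~\ref{sec:DF} adapts the method of Donnelly and Fefferman \cite{DF}. Section~\ref{sec:rank} uses Faddeev's Green function \cite{Faddeev}, and a Laplace transform of the kind by which Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS} showed that corners always scatter. The dimension count in the Appendix follows Bourgain and Klein \cite{BKl}.

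\section{Minami's estimate through Birman--Schwinger operators}\label{sec:criterion}

The operators $H_\omega$ are uniformly bounded below and have $O(|\Lambda|)$ eigenvalues below $E_0$. We may therefore assume that $0<\varepsilon:=|I|\le1$ and that $I$ and all energies $\lambda$ lie in a fixed compact interval. Constants $C,c>0$ may depend on this interval and on the data in (A1)--(A3). We write $\|\cdot\|_B$ for the norm of $L^2(B)$. For a set $S$ of cells, $\omega_S=(\omega_m)_{m\in S}$ and $U_S=\sum_{m\in S}f_m$. By unique continuation, the ordered eigenvalues $E_k(H_\omega+sU_S)$ are strictly increasing in $s$.

\begin{lemma}\label{lem:average}
For each nonempty $S$ there are random variables $\theta_S>0$ and $\xi_S(\lambda)\ge0$, not depending on $\omega_S$, with the following properties. For all $\omega_S\in[-M-2,M+2]^S$,
\begin{equation}\label{thetaxi}
\int_{-1}^1\tr\one_I(H_\omega+sU_S)\,ds\le\theta_S,\qquad
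\sum_{|s|\le2}\dim\ker(H_\omega+sU_S-\lambda)\le\xi_S(\lambda).
\end{equation}
Moreover,
\begin{equation}\label{moment}
\int_I\E\big(\theta_S(1+\xi_S(\lambda))\big)\,d\lambda\le C|S|\,|\Lambda|\,\varepsilon^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z-i\varepsilon$ be the midpoint of $I$, $Y=(U_S+\varepsilon)^{1/2}$ and $G=(H_\omega-z-iU_S)^{-1}$. Then $\im G=G^*Y^2G$, and hence $\|YGY\|\le1$. Put
\[
g_{S,m}(\omega)=\tr\chi_m(\im G)\chi_m=\|YG\chi_m\|_{\HS}^2 .
\]
We need three facts about this quantity.

First, a bounded change of $\omega_S$ changes the potential by at most $CY^2$. By the resolvent identity it changes $g_{S,m}$ by at most a constant factor.

Second, $G$ is the average of $(H_\omega+sU_S-z)^{-1}$ with respect to $ds/\pi(1+s^2)$. As $\one_I(x)\le2\varepsilon\im(x-z)^{-1}$, we get with $M'=M+4$
\begin{equation}\label{cauchy}
\int_{-M'}^{M'}\tr\chi_m\one_I(H_\omega+sU_S)\,ds\le C\varepsilon\, g_{S,m}(\omega).
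\end{equation}

Third, let $N(m)$ consist of $C_m$ and its eight neighbors, and let $\E_{N(m)}$ be the average over $\omega_{N(m)}$. Then
\begin{equation}\label{localav}
\E_{N(m)}\,g_{S,m}\le C .
\end{equation}
To see this, let $u$ be supported in a cell $C_l$. The function $\omega_l\mapsto\langle u,Gu\rangle$ is analytic in the lower half plane. There it has nonnegative imaginary part and modulus at most $\|u\|^2/(f_-|\im\omega_l|)$. Therefore
\begin{equation}\label{specav}
\int_\R\|YGu\|^2d\omega_l=\int_\R\im\langle u,Gu\rangle\,d\omega_l\le\pi\|u\|^2/f_- .
\end{equation}
Choose a smooth cutoff $\eta$ supported in $N(m)$ and equal to one near $\overline{C_m}$. With $R_0=(1-\Delta)^{-1}$ we have $G\chi_m=\eta R_0\chi_m-GZ$, where
\[
Z=-[\Delta,\eta]R_0\chi_m+\Big(V_0+\sum_l\omega_lf_l-z-iU_S-1\Big)\eta R_0\chi_m .
\]
Both $\eta R_0\chi_m$ and $[\Delta,\eta]R_0\chi_m$ map $L^2$ boundedly to $H^2$-functions supported in $N(m)$. So their Hilbert--Schmidt norms are bounded. Thus $Z=\sum_{l\in N(m)}\chi_l(Z_l+\omega_lZ_l')$, with non-random $Z_l,Z_l'$ of bounded Hilbert--Schmidt norm. Summing \eqref{specav} over an orthonormal basis gives \eqref{localav}.

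Now let $\omega^S$ arise from $\omega$ by setting $\omega_S=0$, and define
\begin{gather*}
\theta_S=C\varepsilon\sum_{m\in\Lambda}g_{S,m}(\omega^S),\\
\xi_S(\lambda)=\#\{k:\ E_k(H_{\omega^S}-M'U_S)\le\lambda\le E_k(H_{\omega^S}+M'U_S)\}.
\end{gather*}
The first two facts and the min-max principle give \eqref{thetaxi}. By the Feynman--Hellmann formula and all three facts,
\begin{equation}\label{ximean}
\int_I\E\,\xi_S(\lambda)\,d\lambda=\E\int_{-M'}^{M'}\tr U_S\one_I(H_{\omega^S}+sU_S)\,ds\le C|S|\varepsilon .
\end{equation}
Again by min-max, $\xi_S\le\xi_{S\cup N(m)}$, and the latter does not depend on $\omega_{N(m)}$. So the first and third facts give
\[
\E\big(g_{S,m}(\omega^S)(1+\xi_S)\big)\le C\,\E(1+\xi_{S\cup N(m)}).
\]
Summing over $m$ and using \eqref{ximean} proves \eqref{moment}.
\end{proof}

The next lemma says that two eigenvalues cannot stay close for long unless the perturbation acts on them as a scalar. It is a virial estimate for the motion of the eigenvalues. Let $A$ be self-adjoint with compact resolvent, with eigenvalues $\mu_a$ and orthonormal eigenvectors $\varphi_a$. For an orthogonal projection $X$ write $X_{ab}=\langle\varphi_a,X\varphi_b\rangle$ and
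\[
\mathcal D(A,X,\theta)=\sum_{\substack{a\ne b:\ |\mu_a|\le1/2\\|\mu_a-\mu_b|\le\theta}}\big((X_{aa}-X_{bb})^2+|X_{ab}|^2\big).
\]

\begin{lemma}\label{lem:virial}
Suppose that $P_t=\one_{[-2,2]}(A+tX)$ satisfies $\tr P_t\le\xi$ and $\tr XP_t\le\kappa$ for $|t|\le1$. Then, for $0<\theta\le1/2$ and with an absolute constant $C$,
\[
\int_{-1}^1\mathcal D(A+tX,X,\theta)\,dt\le C\kappa\xi\theta .
\]
\end{lemma}

\begin{proof}
By Rellich's theorem the eigenvalues and eigenvectors can be chosen analytic in $t$. Discard the finitely many $t\in[-1,1]$ at which distinct branches cross in $[-2,2]$. For the other $t$, the compression of $X$ to each eigenspace in this range is scalar. In particular, $\mathcal D$ does not depend on the choice of the eigenbasis. Moreover,
\[
\mu_a'=X_{aa},\qquad\mu_a''=2\sum_{b:\,\mu_b\ne\mu_a}\frac{|X_{ab}|^2}{\mu_a-\mu_b}.
\]
Fix $\zeta\in C_0^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Let $g(u)=(u^2+\theta^2)^{1/2}$. Then $|g'|\le1$, $g''\ge0$, and $g''\ge1/(3\theta)$ on $[-\theta,\theta]$. Put
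\[
F(x,y)=\zeta(x)\zeta(y)g(x-y),\quad\mathcal V(t)=\sum_{a,b}F(\mu_a,\mu_b),\quad q(x)=\sum_l\partial_1F(x,\mu_l).
\]
Then $|\mathcal V'|=|2\sum_aq(\mu_a)X_{aa}|\le C\kappa\xi$, and
\[
\mathcal V''=\sum_{a,b}\big((X_{aa}\partial_1+X_{bb}\partial_2)^2F\big)(\mu_a,\mu_b)
+2\sum_{\mu_a\ne\mu_b}|X_{ab}|^2\,\frac{q(\mu_a)-q(\mu_b)}{\mu_a-\mu_b}.
\]
In the first sum only eigenvalues in $[-2,2]$ occur. Each term is at least
\[
\zeta(\mu_a)\zeta(\mu_b)g''(\mu_a-\mu_b)(X_{aa}-X_{bb})^2-C(X_{aa}+X_{bb}).
\]
In the second sum at least one of $\mu_a,\mu_b$ lies in $[-2,2]$. The sum of $|X_{ab}|^2$ over such pairs is at most $2\kappa$. Furthermore
\[
q'(x)\ge\zeta(x)\sum_l\zeta(\mu_l)g''(x-\mu_l)-C\xi .
\]
So every difference quotient of $q$ is at least $-C\xi$, and for the pairs occurring in $\mathcal D$ it is at least $1/(3\theta)-C\xi$. Altogether $\mathcal V''\ge\mathcal D/(3\theta)-C\kappa\xi$. Now integrate over $t$.
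\end{proof}

For an integer $R\le L$, let $B_R(n)$ be the square of $R\times R$ cells with $C_n$ in the middle, with a fixed convention for even $R$. We regard it as an open square if $R<L$, and as the whole torus if $R=L$. A cell $C_m$ is \emph{inner} if $N(m)$ belongs to $B_R(n)$.

Let $B=B_R(n)$. We define $\mathcal K_n(R,\delta,\lambda)$ as the set of those $\omega_B\in[-M-1,M+1]^B$ for which there is a complex function $\Psi\in L^2(B)$ with
\begin{equation}\label{Kdef}
\begin{gathered}
\|\Psi\|_B\le1,\qquad\|\chi_n\Psi\|\ge R^{-3},\qquad\|(H_\omega-\lambda)\Psi\|_B\le\delta,\\
\Big|\int f_m\Psi^2\Big|\le\delta\quad\text{for all inner cells }C_m .
\end{gathered}
\end{equation}
Here $H_\omega$ acts in the sense of distributions on $B$. By interior regularity the set is closed.

\begin{theorem}\label{thm:criterion}
Suppose there is $c>0$ such that, for all sufficiently large $R$, all $L\ge R$ and all $n$ and $\lambda$, the Lebesgue measure of $\mathcal K_n(R,\delta,\lambda)$ satisfies
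\begin{equation}\label{hyp}
|\mathcal K_n(R,\delta,\lambda)|\le\delta^{cR^2}
\quad\text{whenever}\quad
\begin{cases}\delta=2\exp(-R^{1.9}),&R<L,\\0<\delta\le2\exp(-R^{1.9}),&R=L.\end{cases}
\end{equation}
Then the conclusion of Theorem~\ref{thm:main} holds.
\end{theorem}

For $R<L$, condition \eqref{hyp} does not involve the exterior of $B$. The case $R=L$ is needed to reach arbitrarily short intervals in a fixed volume.

\begin{proof}
Let $j_0$ be large and $L\ge2^{j_0}$. For $j\ge j_0$ put $R_j=\min(2^j,L)$ and $\delta_j=\exp(-2^{1.9j})$.

\emph{Step 1. Choice of a cell and a scale.} Call $\psi\ne0$ \emph{centered} at $n$ if $\|\psi\|_{B_{R_j}(n)}\le R_j^2\|\chi_n\psi\|$ for all $j$. The cells at which a normalized $\psi$ is not centered carry mass at most $\sum R^{-2}\le1/2$, where the sum runs over the distinct values of $R_j$.

Fix $n$. Let $j(\omega,\lambda)$ be the least $j\ge j_0$ with $\omega\notin\mathcal K_n(R_j,\delta_j,\lambda)$, or $\infty$ if there is none. Put $F_j(\omega,\lambda)=N_I-1$ if all $|\omega_m|\le M$, $j(\omega,\lambda)=j$, and $H_\omega$ has a real eigenfunction for $\lambda\in I$ which is centered at $n$. Otherwise put $F_j=0$. With
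\[
Z_j=\E\sum_{\lambda\in I}\tr\big(\chi_n\one_{\{\lambda\}}(H_\omega)\big)F_j(\omega,\lambda)
\]
we have $\E(N_I(N_I-1))\le2\sum_n\sum_{j\le\infty}Z_j$. So it suffices to show that $\sum_{j\le\infty}Z_j\le C|\Lambda|\varepsilon^2$.

\emph{Step 2. Passage to fixed energy.} Fix $j<\infty$. Write $R=R_j$, $\delta=\delta_j$, $B=B_R(n)$, $U=U_B$, $\theta=\theta_B$ and $\xi=\xi_B(\lambda)$, and fix the couplings outside $B$. In $L^2(B,U\,dx)$ define
\[
A_\omega\varphi=U^{-1}(H_\omega-\lambda)\varphi
\]
on the restrictions of those $\varphi\in H^2(\Lambda)$ for which $(H_\omega-\lambda)\varphi=0$ outside $B$. Choose $s$ with $\lambda\notin\sigma(H_\omega+sU)$. Then $A_\omega+s$ is the inverse of the Birman--Schwinger operator $\one_B(H_\omega+sU-\lambda)^{-1}U$, which is compact, self-adjoint and injective. Thus $A_\omega$ is self-adjoint with compact resolvent.

A number $\mu$ is an eigenvalue of $A_\omega$ exactly if $\lambda$ is an eigenvalue of $H_\omega-\mu U$, and the eigenfunctions correspond by restriction. Increasing $\omega_m$ by $t$ adds $t\chi_m$ to $A_\omega$. For $\omega_B\in[-M-2,M+2]^B$, the projection $P=\one_{[-2,2]}(A_\omega)$ satisfies
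\begin{equation}\label{traces}
\tr P\le\xi,\qquad\tr\chi_mP\le C\quad\text{for inner cells }C_m .
\end{equation}
The first bound is \eqref{thetaxi}. The second holds because $\|\varphi\|_{H^2(C_m)}\le C\|\varphi\|_B$ on the range of $P$, and the embedding $H^2(C_m)\subset L^2(C_m)$ is Hilbert--Schmidt.

Let $\mu_a,\varphi_a$ be the eigenvalues and real orthonormal eigenvectors of $A_\omega$. Let $\omega-\mu$ denote the configuration in which all couplings in $B$ are lowered by $\mu$. We bound the law of $\omega_B$ by $C^{R^2}$ times Lebesgue measure, which is invariant under these shifts, and we average over $|\mu|\le\delta/2$. Along each analytic eigenvalue branch of $H_\omega-\mu U$ we then take the eigenvalue as the new variable. By the Feynman--Hellmann formula this gives
\begin{equation}\label{Zj}
\begin{gathered}
Z_j\le\frac{C^{R^2}}\delta\int_I\E\int_{\R^B}W\,d\omega_B\,d\lambda,\\
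W=\sum_{|\mu_a|\le\delta/2}\|\varphi_a\|_{C_n}^2\,F_j(\omega-\mu_a,\lambda).
\end{gathered}
\end{equation}
Here $\E$ acts on the couplings outside $B$. Note that $\sum_{|\mu_a|\le2}\|\varphi_a\|^2_{C_n}\le C$ by \eqref{traces}.

Let $\Omega$ be the $\delta/2$-neighborhood of $\{\omega_B:W\ne0\}$ in the maximum norm. It lies in $[-M-1,M+1]^B$. If $j>j_0$, the minimality of $j(\omega,\lambda)$ shows that each of its points restricts to a point of $\mathcal K_n(R_{j-1},2\delta_{j-1},\lambda)$. Hence, by \eqref{hyp},
\begin{equation}\label{Omega}
|\Omega|\le C^{R^2}p_j,\qquad p_{j_0}=1,\quad p_j=(2\delta_{j-1})^{cR_{j-1}^2}\quad(j>j_0).
\end{equation}

\emph{Step 3. The bound on $W$.} We claim that
\begin{equation}\label{Wbound}
\int W\,d\omega_B\le CR^2\delta^{-3}\,\theta(1+\xi)\,|\Omega| .
\end{equation}
Consider a nonzero term of $W$ and put $\omega'=\omega-\mu_a$. Follow an eigenvalue of $H_{\omega'}$ in $I$ along $H_{\omega'}+sU$, in the direction of $\lambda$. It stays in $I$ until it reaches $\lambda$. By \eqref{thetaxi}, at most $\xi$ eigenvalues reach $\lambda$ with $|s|\le1$, and at most $\theta$ fail to do so. Thus $N_I(\omega')\le\xi+\theta$. If $\theta\ge\delta$, this proves \eqref{Wbound}.

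Let $\theta<\delta$. By \eqref{thetaxi}, every eigenvalue in $I$ now reaches $\lambda$ with $|s|\le\theta$. Therefore
\[
N_I(\omega')-1\le\#\{b\ne a:\ |\mu_b-\mu_a|\le\theta\}.
\]
Choose the eigenbasis so that each eigenspace which contributes to $W$ contains a basis vector centered at $n$. Then $W$ is at most a constant times the number of pairs $a\ne b$ such that $F_j(\omega-\mu_a,\lambda)\ne0$, $\varphi_a$ is centered, $|\mu_a|\le\delta/2$ and $|\mu_a-\mu_b|\le\theta$.

For such a pair, $\Psi=\frac12f_-^{1/2}(\varphi_a+i\varphi_b)$ satisfies the first line of \eqref{Kdef} at $\omega'=\omega-\mu_a$. With $X=\chi_m$ we have
\[
\int f_m\Psi^2=\tfrac14f_-\,(X_{aa}-X_{bb}+2iX_{ab}).
\]
Since $\omega'\notin\mathcal K_n(R,\delta,\lambda)$, this exceeds $\delta$ in modulus for some inner cell. Hence, for almost every $\omega_B$,
\[
W\le C\delta^{-2}\sum_{m\text{ inner}}\mathcal D(A_\omega,\chi_m,\theta).
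\]
By averaging over shifts of $\omega_m$, and then by Lemma~\ref{lem:virial} and \eqref{traces},
\begin{align*}
\int_{\{W\ne0\}}\mathcal D(A_\omega,\chi_m,\theta)\,d\omega_B
&\le\frac1\delta\int_\Omega\int_{-\delta/2}^{\delta/2}\mathcal D(A_\omega+t\chi_m,\chi_m,\theta)\,dt\,d\omega_B\\
&\le C\delta^{-1}\xi\theta\,|\Omega| .
\end{align*}
This proves \eqref{Wbound}.

\emph{Step 4. Summation.} From \eqref{Zj}, \eqref{Omega}, \eqref{Wbound} and \eqref{moment} we get
\[
Z_j\le C^{R_j^2}\delta_j^{-4}p_j\,|\Lambda|\varepsilon^2,
\]
with $C$ independent of $j_0$. We have $R_j\le2R_{j-1}$ and $\delta_j\ge\delta_{j-1}^4$. So, if $j_0$ is large, $C^{R_j^2}\delta_j^{-4}p_j\le\delta_{j-1}$ for all $j>j_0$. These numbers are summable.

Finally, \eqref{Zj} and \eqref{Omega} hold at every scale $j$ with $Z_\infty$ and $F_\infty$ in place of $Z_j$ and $F_j$. The trivial bound $W\le C|\Lambda|$ then gives $Z_\infty\le C|\Lambda|\delta_{j-1}$ for all $j>j_0$. Thus $Z_\infty=0$.
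\end{proof}

\section{A variant of the Donnelly--Fefferman argument}\label{sec:DF}

This section and the next are deterministic. We identify $\R^2$ with $\C$, write $D(x,r)$ for discs, and put $D_r=D(0,r)$. Fix $K$ and let $\rho$ be large. We consider a real potential $V$ with $|V|\le K$ and a complex function $\Psi$ such that
\begin{equation}\label{standing}
\begin{gathered}
(-\Delta+V)\Psi=0\ \text{ in }D_{3\rho},\qquad\|\Psi\|_{D_{3\rho}}\le2,\\
\|\Psi\|_{D(x,1)}\ge\exp(-\rho^{1.4})\ \text{ for all }x\in D_\rho .
\end{gathered}
\end{equation}
Constants depend only on $K$ and $f$.

We will probe $\Psi$ near lattice points, on the length scale $1/h$, where
\[
h=\rho^{0.8}.
\]
For this $\Psi$ should not have an approximate zero of high order there. For $v\in10\Z^2\cap D_{\rho/2}$ put
\[
\alpha_v=\max_{|x-v|\le2}|\Psi(x)|\,e^{-h|x-v|/10}.
\]
By \eqref{standing}, $\alpha_v\ge\exp(-2\rho^{1.4})$. Given $T$, call $v$ \emph{good} if the maximum is attained at some point with $|x-v|\le T/h$.

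\begin{proposition}\label{prop:good}
There is $T$ such that, for large $\rho$, at least $\rho^2/800$ points are good.
\end{proposition}

\begin{proof}
Let $\varphi\in H^2$ have compact support, and let $\Phi$ be real and smooth near this support. The operator $d=e^{\Phi/2}\bar\partial e^{-\Phi/2}$ satisfies $d^*d-dd^*=\frac14\Delta\Phi$. Hence $\int|\bar\partial\varphi|^2e^\Phi\ge\frac14\int\Delta\Phi\,|\varphi|^2e^\Phi$, and the same holds for $\partial$. Applying this to $\varphi$, $\partial\varphi$ and $\bar\partial\varphi$ gives
\begin{equation}\label{dbar}
\int|\nabla\varphi|^2e^\Phi\ge\int\Delta\Phi\,|\varphi|^2e^\Phi,\qquad
\int|\Delta\varphi|^2e^\Phi\ge\int\Delta\Phi\,|\nabla\varphi|^2e^\Phi .
\end{equation}

Let $\ell=10\lceil\rho^{0.7}\rceil$. Take a half-open square of side $\ell$ in $D_{\rho/2}$, with center $x_0$. It contains $\ell^2/100$ points of $10\Z^2$. Let $\mathcal B$ be the set of those which are not good. It suffices to show that $|\mathcal B|\le\ell^2/200$, because disjoint squares of this kind cover an area of at least $\rho^2/4$.

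For $v\in\mathcal B$ let $x_v$ be a maximum point and $r_v=|x_v-v|\in(T/h,2]$. Then
\begin{equation}\label{hole}
\sup_{D(v,r_v/2)}|\Psi|\le e^{-hr_v/20}|\Psi(x_v)| .
\end{equation}
With $t=K+1$ and a constant $k\ge1$ to be chosen, let
\[
\Phi(x)=t|x-x_0|^2+\sum_{v\in\mathcal B}\Big(\log(|x-v|^2+r_v^2)-(k+2)\log|x-v|\Big).
\]
Away from $\mathcal B$ we have $\Delta\Phi=4t+\sum_v4r_v^2(|x-v|^2+r_v^2)^{-2}$. Let $\eta$ be a standard cutoff which vanishes on the discs $D(v,r_v/8)$ and outside $D(x_0,10\ell+1)$, and equals one on $D(x_0,10\ell)\setminus\bigcup_vD(v,r_v/4)$. Put $\varphi=\eta\Psi$. From \eqref{dbar} and $16t^2-2K^2\ge1$ we obtain
\begin{equation}\label{DFmain}
\int|\varphi|^2e^\Phi+c\sum_{v\in\mathcal B}r_v^{-2}\int_{D(v,2r_v)}|\nabla\varphi|^2e^\Phi\le2\int\big|[\Delta,\eta]\Psi\big|^2e^\Phi .
\end{equation}

Let $w_v$ be the minimum of $e^\Phi$ on the annulus $r_v/8\le|x-v|\le2r_v$. The terms of $\Phi$ which do not belong to $v$ have total gradient at most $Ck\ell$ there. So the oscillation of $\Phi$ on the annulus is at most $Ck(1+\ell r_v)$.

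As $\varphi$ vanishes on $D(v,r_v/8)$, Poincar\'e's inequality and the local boundedness of solutions give
\[
\int_{D(v,2r_v)}|\nabla\varphi|^2\ge cr_v^{-2}\|\Psi\|^2_{D(x_v,r_v/2)}\ge c|\Psi(x_v)|^2 .
\]
Thus $v$ contributes at least $cw_vr_v^{-2}|\Psi(x_v)|^2$ to the left side of \eqref{DFmain}. By Caccioppoli's inequality and \eqref{hole}, the disc $D(v,r_v/4)$ contributes at most
\[
Cw_vr_v^{-2}|\Psi(x_v)|^2\exp\big(Ck(1+\ell r_v)-hr_v/10\big)
\]
to the right side. Now $\ell=o(h)$ and $hr_v>T$. If $T$ and $\rho$ are large, depending on $k$, the second contribution is absorbed by the first. Only the outer annulus then remains on the right.

On that annulus $\Phi\le C\ell^2+|\mathcal B|(1-k\log9\ell)$. On a unit disc whose center has distance $3\ell/2$ from $x_0$, we have $\eta=1$ and $\Phi\ge-k|\mathcal B|\log3\ell$. So \eqref{standing} gives
\[
\exp(-2\rho^{1.4})\le C\exp\big(C\ell^2-(k\log3-1)|\mathcal B|\big),
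\]
with $C$ independent of $k$. Since $\rho^{1.4}\le\ell^2$, a large $k$ forces $|\mathcal B|\le\ell^2/200$.
\end{proof}

\section{Scattering at corners}\label{sec:rank}

By a \emph{right inverse} we mean a bounded operator $G$ on $L^2(D_{3\rho})$ such that $(-\Delta+V)Gg=g$ in the sense of distributions for all $g$. If the coupling at $m$ is increased by $t$, a solution $\Psi$ changes by $-tG(f_m\Psi)$ to first order, where $G$ depends on the exterior. The derivative of \eqref{balanced} is therefore governed by the matrix
\begin{equation}\label{Jdef}
J_{nm}=\int f_n\Psi\;G(f_m\Psi)\,dx,\qquad C_n,C_m\subset D_\rho .
\end{equation}
There is no complex conjugation in \eqref{Jdef}.

\begin{theorem}\label{thm:rank}
Assume (A2) and \eqref{standing}, and let $G$ be any right inverse with $\|G\|\le\exp(\rho^{1.5})$. If $\rho$ is large, then $J$ has at least $\rho^2/2000$ singular values greater than $\exp(-C\rho^{1.8})$.
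\end{theorem}

We will see that the choice of $G$ affects only $o(\rho^2)$ singular values. So we may use an exponentially growing Green function. After rescaling, the matrix is then dominated by pairs of cells which touch at a corner. We first compute the contribution of one such pair.

Let $E_1$ be the exponential integral and
\[
\Gamma(z)=\frac1{2\pi}\re E_1(z)=\frac1{2\pi}\Big(-\gamma_{\rm Euler}-\log|z|+\re\int_0^z\frac{1-e^{-t}}t\,dt\Big).
\]
For every $\tau\in\C\setminus\{0\}$, the function $x\mapsto\Gamma(\tau x)$ is a fundamental solution of $-\Delta$. The classical asymptotics $E_1(z)\sim e^{-z}/z$, uniform for $|\arg z|\le\pi$, give
\begin{equation}\label{Gammabound}
e^{\re z}|\Gamma(z)|\le C\log(1+1/|z|).
\end{equation}
Let $Q$ be the first quadrant and
\[
\Sigma=\{\tau:\ 1<|\tau|<2,\ -\pi/3<\arg\tau<-\pi/6\}.
\]
Then $\re(\tau x)\ge|x|/2$ for $x\in Q$ and $\tau\in\Sigma$.

\begin{lemma}\label{lem:corner}
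Let $P\ne0$ be a complex-valued harmonic function on $\C$ with $|P(x)|\le e^{|x|/10}$. Then
\[
\gamma_P(\tau)=\int_Q\int_QP(x)\,\Gamma(\tau(x+y))\,P(-y)\,dx\,dy
\]
is nonzero for almost every $\tau\in\Sigma$.
\end{lemma}

\begin{proof}
The integral converges absolutely by \eqref{Gammabound} and is harmonic in $\tau$. So it suffices to exclude $\gamma_P\equiv0$. As $\partial_\tau\Gamma(\tau x)=-e^{-\tau x}/(4\pi\tau)$,
\[
-4\pi\tau\,\partial_\tau\gamma_P=L_+L_-,\qquad L_\pm(\tau)=\int_QP(\pm x)e^{-\tau x}\,dx .
\]
Write $P=a_0+\sum_{j\ge1}(a_jx^j+b_j\bar x^j)$ and put $b_0=0$. Estimating Fourier coefficients on the circle of radius $2r$ gives $\sum_j(|a_j|+|b_j|)r^j\le Ce^{r/5}$. We may thus integrate term by term in polar coordinates, and we find
\[
L_\pm(\tau)=-i\sum_{j\ge0}(\pm1)^j(j+1)!\,(a_j+\epsilon_jb_j)\,\tau^{-j-2},\qquad\epsilon_j=\frac{1+(-1)^j}{2j+2}.
\]
If $\gamma_P\equiv0$, one of the holomorphic functions $L_\pm$ vanishes identically. In either case $a_j+\epsilon_jb_j=0$ for all $j$, and in particular $a_0=0$. As $\Gamma$ is real, also $\gamma_{\bar P}\equiv0$. This gives $b_j+\epsilon_ja_j=0$ for $j\ge1$. Since $0\le\epsilon_j\le1/3$ for $j\ge1$, it follows that $P=0$.
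\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
\emph{Step 1. Choice of $\tau$.} The cells $C_v$ and $C_{v-e}$ touch at $v$. For good $v$ put $\Psi_v(x)=\Psi(v+x/h)/\alpha_v$ and
\begin{align*}
d_v(\tau)&=h^4\alpha_v^{-2}\iint(f_v\Psi)(x)\,\Gamma(h\tau(x-y))\,(f_{v-e}\Psi)(y)\,dx\,dy\\
&=\int_Q\int_Qf(x/h)\Psi_v(x)\,\Gamma(\tau(x+y))\,f(e-y/h)\Psi_v(-y)\,dx\,dy .
\end{align*}
For $|x|\le2h$ we have $|\Psi_v|\le e^{|x|/10}$ and $|\Delta\Psi_v|\le Kh^{-2}|\Psi_v|$. As $v$ is good, $\max_{|x|\le T}|\Psi_v|\ge1$.

Consider any sequence of such functions with $\rho\to\infty$. A subsequence converges locally uniformly to a function $P$ as in Lemma~\ref{lem:corner}. By (A2), \eqref{Gammabound} and dominated convergence, $d_v$ then converges uniformly on $\Sigma$ to a positive multiple of $\gamma_P$. Arguing by contradiction, we conclude that there is $\gamma>0$ with the following property: for large $\rho$ and every good $v$, the bound $|d_v|\ge\gamma$ holds on at least half of the area of $\Sigma$.

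By Fubini's theorem and Proposition~\ref{prop:good}, we can fix $\tau\in\Sigma$ and a set $\mathcal G$ of good points with
\[
|\mathcal G|\ge\rho^2/1600,\qquad|d_v(\tau)|\ge\gamma\quad(v\in\mathcal G).
\]

\emph{Step 2. A growing Green function.} Put $\vartheta(x)=\re(h\tau x)$. Let $k$ be the operator on $L^2(D_{3\rho})$ with kernel $e^{\vartheta(x-y)}\Gamma(h\tau(x-y))$. By \eqref{Gammabound}, the kernel is bounded by $C/(h|x-y|)$. Its square integral in either variable is at most $Ch^{-2}\log\rho$. Hence
\[
\|k\|_{\HS}^2\le C\nu,\qquad\nu:=\rho^2h^{-2}\log\rho=\rho^{0.4}\log\rho .
\]
There is thus an orthogonal projection $\Pi$ of rank $O(\nu)$ such that $S=(1-\Pi)Vk$ has norm at most $1/2$. Define
\[
\tilde G=e^{-\vartheta}k(1+S)^{-1}e^{\vartheta}.
\]
Then $\|\tilde G\|\le\exp(C\rho^{1.8})$. From $-\Delta e^{-\vartheta}k=e^{-\vartheta}$ we get
\begin{equation}\label{almostinv}
(-\Delta+V)\tilde G=1+e^{-\vartheta}\,\Pi\,Vk(1+S)^{-1}e^{\vartheta}.
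\end{equation}
Let $\tilde J$ be the matrix \eqref{Jdef} formed with $\tilde G$.

\emph{Step 3. The singular values of $\tilde J$.} For $v\in\mathcal G$ let
\[
p_v=h^2\alpha_v^{-1}e^{-\vartheta(\cdot-v)}f_v\Psi,\qquad
q_v=h^2\alpha_v^{-1}e^{\vartheta(\cdot-v)}f_{v-e}\Psi .
\]
Both functions are supported in $D(v,2)$ and bounded by $h^2e^{-2h|x-v|/5}$. So their $L^1$-norms are bounded. Let $p,q:\C^{\mathcal G}\to L^2(D_{3\rho})$ be the maps with these columns, and let $p^\top$ be the transpose of $p$. By Minkowski's inequality,
\[
\|p^\top k\|_{\HS}^2+\|kq\|_{\HS}^2\le C\nu .
\]
Consider
\[
\mathcal M=p^\top k(1+S)^{-1}q=p^\top kq-(p^\top k)(1+S)^{-1}(1-\Pi)V(kq).
\]
The last term has Hilbert--Schmidt norm $O(\nu)$. The diagonal entries of $p^\top kq$ are the $d_v(\tau)$. Its other entries are bounded by $C/(h|v-v'|)$, so the sum of their squares is $O(\nu)$. Hence $\mathcal M$ differs from ${\rm diag}(d_v(\tau))$ by $O(\nu)$ in Hilbert--Schmidt norm. It therefore has at least $|\mathcal G|-O(\nu^2)$ singular values greater than $\gamma/2$. Here $\nu^2=o(\rho^2)$.

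Now
\[
\mathcal M_{vv'}=\big(h^2\alpha_v^{-1}e^{\vartheta(v)}\big)\,\tilde J_{v,v'-e}\,\big(h^2\alpha_{v'}^{-1}e^{-\vartheta(v')}\big),
\]
and the factors in parentheses are at most $\exp(C\rho^{1.8})$. So $\tilde J$ has at least $|\mathcal G|-o(\rho^2)$ singular values greater than $\exp(-C\rho^{1.8})$.

\emph{Step 4. Return to $G$.} By \eqref{almostinv}, $G-\tilde G$ maps a subspace of codimension $O(\nu)$ to solutions of $(-\Delta+V)u=0$ in $D_{3\rho}$. Its norm is at most $\exp(C\rho^{1.8})$. Apply Lemma~\ref{lem:carleman}(b) with $N=\lceil\rho^{1.95}\rceil$. It shows that $J-\tilde J$ is the sum of a matrix of rank $O(\rho^{1.95})$ and a matrix of norm at most $\exp(-c\rho^{1.95})$. The theorem follows.
\end{proof}

\section{Absence of local symmetries}\label{sec:local}

In view of Theorem~\ref{thm:criterion}, the following proposition completes the proof of Theorem~\ref{thm:main}. The idea is a count of dimensions. Up to small errors, solutions depend on $o(R^2)$ parameters, while \eqref{balanced} imposes at least $cR^2$ independent conditions on the couplings.

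\begin{proposition}\label{prop:rare}
Under (A1) and (A2), the bound \eqref{hyp} holds.
\end{proposition}

\begin{proof}
We may assume that $n=0$. Put $\rho=R/20$, $\sigma=\delta^{1/2}$ and $\Theta=\exp(\rho^{1.5})$. For large $R$, the quantities $\Theta$ and $\exp(C\rho^{1.8})$ are smaller than any fixed positive power of $1/\delta$.

Let $p\le\pi\rho^2$ be the number of cells contained in $D_\rho$, and fix the couplings of all other cells. Cover the range $[-M-1,M+1]^p$ of the remaining couplings by at most $(C/\sigma)^p$ cubes of side $\sigma$. Consider one of these cubes, with center $\omega^0$. Write
\[
H_{\omega^0}-\lambda=-\Delta+V,\qquad x=\omega-\omega^0,\qquad W_x=\sum_mx_mf_m .
\]
Then $W_x$ is supported in $D_\rho$ and $|W_x|\le\sigma$. If $\Psi$ satisfies \eqref{Kdef} at $\omega$, then
\begin{equation}\label{source}
g:=(-\Delta+V)\Psi=-W_x\Psi+O(\delta)\quad\text{in }L^2(B).
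\end{equation}

\emph{Step 1. Parametrization of the solutions.} We claim that there are a right inverse $G$ with $\|G\|\le\Theta$ and a subspace $\mathcal S\subset L^2(D_\rho)$ of dimension $O(\rho^{1.95})$, both independent of $x$ and $\Psi$, such that
\begin{equation}\label{param}
\Psi=s-GW_x\Psi+O(\Theta\delta)\quad\text{in }L^2(D_\rho),\qquad s\in\mathcal S,\quad\|s\|\le2 .
\end{equation}
The bound on $s$ follows from the equation. Let $G_0$ be the right inverse of Lemma~\ref{lem:carleman}(a).

If $R<L$, take $G=G_0$. Then $\Psi-Gg$ is a solution in $D_{3\rho}$ of norm at most $2$. By Lemma~\ref{lem:carleman}(b) with $N=\lceil\rho^{1.95}\rceil$, its restriction to $D_\rho$ lies within $2e^{-cN}\le\delta$ of a fixed space of dimension at most $2N$.

If $R=L$, let $\Pi$ be the spectral projection of $H_{\omega^0}-\lambda$ for the interval $[-\exp(-L^{1.4}),\exp(-L^{1.4})]$. Its rank is $O(L^{4/3})$ by Lemma~\ref{lem:carleman}(d). With the obvious extensions by zero and restrictions,
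\[
G=(H_{\omega^0}-\lambda)^{-1}(1-\Pi)+G_0\Pi
\]
is a right inverse with $\|G\|\le\Theta$. We have $\Psi=\Pi\Psi+(H_{\omega^0}-\lambda)^{-1}(1-\Pi)g$. So \eqref{param} follows from \eqref{source}, with $\mathcal S$ spanned by the restricted ranges of $\Pi$ and $G_0\Pi$.

\emph{Step 2. Linearization.} Cover the ball of radius $2$ in $\mathcal S$ by at most $(C/\delta)^{2\dim\mathcal S}$ sets of diameter $\delta$. Let $(x,\Psi,s)$ and $(x',\Psi',s')$ be as above, with $s$ and $s'$ in the same set. Subtracting the two equations \eqref{param} first gives $\|\Psi-\Psi'\|_{D_\rho}\le C\Theta\sigma$. Inserting this once more gives
\[
\Psi-\Psi'=-GW_{x-x'}\Psi'+O(\Theta^2\delta)\quad\text{in }L^2(D_\rho).
\]
The function $\Psi''=\Psi'-G(-\Delta+V)\Psi'$ is an exact solution in $D_{3\rho}$, and $\|\Psi''-\Psi'\|_{D_{3\rho}}\le2\Theta\sigma$. By Lemma~\ref{lem:carleman}(c), applied to $\Psi'$, it satisfies \eqref{standing}. Let $J$ be the matrix \eqref{Jdef} for $\Psi''$ and $G$. For every cell $C_m\subset D_\rho$,
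\[
\int f_m(\Psi^2-\Psi'^2)=-2\big(J(x-x')\big)_m+O(\Theta^2\delta).
\]
By \eqref{Kdef}, the left side has modulus at most $2\delta$. Hence $|J(x-x')|\le C\rho\,\Theta^2\delta$.

\emph{Step 3. Volume.} Keep $(x',\Psi',s')$ fixed. For real vectors $y$ we have $|Jy|^2=\langle y,Ny\rangle$, where $N=\frac12(J^*J+\overline{J^*J})$ is real symmetric and $N\ge\frac12J^*J$. By Theorem~\ref{thm:rank}, there is thus a subspace of $\R^p$, of dimension $r\ge\rho^2/2000$, on which the projection of $x-x'$ has length at most
\[
\exp(C\rho^{1.8})\,\delta\le\delta^{3/4}.
\]
So the points $x$ which belong to one set of the covering lie in a set of volume at most
\[
(2\delta^{3/4})^r(2\sigma\sqrt p\,)^{p-r}\le\sigma^p(2\sqrt p\,)^p\,\delta^{r/4}.
\]
We sum over the covering and over the cubes, and integrate over the other couplings. This gives
\[
|\mathcal K_0(R,\delta,\lambda)|\le(CR)^{R^2}\,(C/\delta)^{C\rho^{1.95}}\,\delta^{\rho^2/8000}\le\delta^{cR^2}
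\]
for large $R$.
\end{proof}

\begin{appendix}

\section{Background}

We collect the consequences of quantitative unique continuation which were used above. Let $V$ be real with $|V|\le K$, let $\mathcal L=-\Delta+V$, and let $\rho$ be large. We rely on two known results.

The first is the Carleman estimate of Bourgain and Kenig \cite[Lemma~3.15]{BKe}. There is a strictly increasing function $w$ on $(0,10)$ with $C^{-1}\le w(r)/r\le C$ such that
\[
\alpha^3\int w(|x|)^{-1-2\alpha}|\varphi|^2\le C\int w(|x|)^{2-2\alpha}|\Delta\varphi|^2
\]
for $\alpha\ge C$ and $\varphi\in C_0^\infty(D_{10}\setminus\{0\})$. Rescaling and absorbing the potential gives, with $w_y(x)=w(|x-y|/\rho)$,
\begin{equation}\label{carleman}
\|w_y^{-\beta}\varphi\|\le\|w_y^{-\beta}\mathcal L\varphi\|\qquad\text{for }\beta\ge\beta_0:=C_K\rho^{4/3}.
\end{equation}
This holds for all $\varphi\in H^2$ with compact support in $D(y,10\rho)\setminus\{y\}$.

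The second is the theorem of Hartman and Wintner \cite{HW}, see also \cite[Section~3]{BKl}. A nonzero solution of $\mathcal Lu=0$ in a disc around $0$ has the form $u=P_j+o(|x|^j)$, where $P_j\ne0$ is a homogeneous harmonic polynomial of some degree $j$. So the requirement $u=O(|x|^N)$ amounts to at most $2N$ linear conditions.

\begin{lemma}\label{lem:carleman}
(a) There is a right inverse $G_0$ of $\mathcal L$ on $L^2(D_{3\rho})$ with $\|G_0\|\le\exp(C\rho^{4/3})$.

(b) Let $N\ge\beta_0+2$ be an integer. The space of solutions of $\mathcal Lu=0$ in $L^2(D_{3\rho})$ has a closed subspace of codimension at most $2N$ on which $\|u\|_{D_\rho}\le e^{-cN}\|u\|_{D_{3\rho}}$.

(c) If $\|u\|_{D_{5\rho}}\le1$ and $\|\chi_0u\|\ge\rho^{-4}$, then for all $y\in D_\rho$
\[
\|u\|_{D(y,1)}+\|\mathcal Lu\|_{D_{5\rho}}\ge\exp(-C\rho^{4/3}\log\rho).
\]

(d) On a torus of large side $L$, the operator $\mathcal L$ has at most $CL^{4/3}$ eigenvalues of modulus at most $\exp(-L^{1.4})$.
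\end{lemma}

\begin{proof}
Commutators with cutoff functions are estimated by Caccioppoli's inequality throughout.

(a) Take $|y|=4\rho$ in \eqref{carleman}. This gives $\|\varphi\|\le\exp(C\rho^{4/3})\|\mathcal L\varphi\|$ on $C_0^\infty(D_{3\rho})$. So $\mathcal L$ has a bounded left inverse on this space. Its adjoint is $G_0$.

(b) Let $u=O(|x|^N)$. Apply \eqref{carleman} with $y=0$ and $\beta=N-2$ to $u$, cut off at a small radius $r$ and between the radii $2\rho$ and $2\rho+1$. The inner error is $O(r)$ and disappears as $r\to0$. We are left with $w(1)^{-\beta}\|u\|_{D_\rho}\le Cw(2)^{-\beta}\|u\|_{D_{3\rho}}$. This inequality passes to the closure of the subspace.

(c) Apply \eqref{carleman} with $\beta=\beta_0$ to $\eta u$. Here $\eta=1$ on $D(y,3\rho)\setminus D(y,1/4)$, and $\eta=0$ on $D(y,1/8)$ and outside $D(y,3\rho+1)$. If $m$ denotes the left side of the claim, we get
\[
\|\chi_0u\|\le(C\rho)^{\beta_0}m+C\big(w(2)/w(3)\big)^{\beta_0}.
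\]
The last term is $o(\rho^{-4})$.

(d) Take $\rho=L$. Let $\psi$ be a normalized element of the spectral subspace in question, extended periodically to the plane. Then $u=\psi-G_0\mathcal L\psi$ is a solution in $D_{3L}$ which depends linearly on $\psi$. By (a), $\|u-\psi\|_{D_{3L}}\le1/2$. Thus $\|u\|_{D_L}\ge1/2$ and $\|u\|_{D_{3L}}\le C$. So $u$ does not lie in the subspace from (b) with $N=\lceil\beta_0\rceil+2$. The spectral subspace therefore has dimension at most $2N$.
\end{proof}

\end{appendix}

\end{document}
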